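\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}

\begin{document}

\begin{center}
\Large\bf On the number of representations of an integer\\
as a sum of three cubes or of three fourth powers
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

We prove that an integer $n$ has $O(n^{1/3}/\log n)$ representations as a sum of three positive cubes, and $O(n^{1/4}(\log n)^{-1/4+\varepsilon})$ representations as a sum of three fourth powers. Hence, for every $k\ge 3$, the number of representations of $n$ as a sum of three positive $k$-th powers is $o(n^{1/k})$. This was known for $k\ge 5$, by work of Heath-Brown and of Salberger. The bound for cubes extends, uniformly in $n$, to the equation $F=n$, where $F$ is any nonsingular ternary cubic form with a rational flex, provided that the points on lines are omitted.

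\section{Introduction}

For integers $k\ge 2$ and $n\ge 1$, let $r_k(n)$ be the number of triples of positive integers $(x,y,z)$ such that
\begin{equation}\label{eq:main}
x^k+y^k+z^k=n.
\end{equation}
Once $z$ is fixed, the divisor bound leaves $O(n^\varepsilon)$ possibilities for $(x,y)$. This gives the trivial estimate
\begin{equation}\label{eq:trivial}
r_k(n)\ll_{k,\varepsilon} n^{1/k+\varepsilon}.
\end{equation}
For $k=2$, the mean value of $r_k(n)$ has order $n^{1/k}$. For $k\ge 3$, one expects $r_k(n)$ to be much smaller, although Mahler \cite{Ma} showed that $r_3(n)\gg n^{1/12}$ when $n$ is a large twelfth power. The first question is whether
\begin{equation}\label{eq:question}
r_k(n)=o(n^{1/k})\qquad (n\to\infty).
\end{equation}

Heath-Brown \cite[Theorem 13]{HB1} lowered the exponent in \eqref{eq:trivial} for $k\ge 8$ by his determinant method. Salberger \cite{Sa} then obtained
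\begin{equation}\label{eq:salberger}
r_k(n)\ll_{k,\varepsilon} n^{2/k^{3/2}+\varepsilon},
\end{equation}
which proves \eqref{eq:question} for $k\ge 5$. For $k=4$ the bound \eqref{eq:salberger} coincides with \eqref{eq:trivial}, and for $k=3$ it is weaker.

For cubes, the strongest statement that we know of is a remark of Conrey and Shah \cite[\S 4]{CS}, according to which Hooley's work yields $r_3(n)\ll n^{1/3}$. Heath-Brown \cite{HB2} showed that $x^3+y^3+z^3=n$ has $O(B^{9/10+\varepsilon}n^{1/10})$ nontrivial solutions in integers of absolute value at most $B$. That result requires $n\ll B^{3/13}$, whereas $r_3(n)$ corresponds to $n\asymp B^3$.

We prove \eqref{eq:question} for the two remaining exponents.

\begin{thm}\label{thm:cubes}
For $n\ge 2$ we have
$$
r_3(n)\ll \frac{n^{1/3}}{\log n}.
$$
\end{thm}

\begin{thm}\label{thm:fourth}
For every $\varepsilon>0$ and for $n\ge 2$ we have
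$$
r_4(n)\ll_\varepsilon \frac{n^{1/4}}{(\log n)^{1/4-\varepsilon}}.
$$
\end{thm}

Together with \eqref{eq:salberger}, or with Remark \ref{rem:k5} below, these theorems give the following.

\begin{cor}\label{cor:all}
The relation \eqref{eq:question} holds for every $k\ge 3$.
\end{cor}

Theorem \ref{thm:cubes} is a special case of a result on cubic surfaces. To state it we fix

\noindent $\bullet$ an integer $\lambda\ne 0$,

\noindent $\bullet$ a binary cubic form $G$ with integer coefficients and nonzero discriminant, such that $G(0,1)\neq 0$.

\noindent For $n\in\Z$, let $\mathbb S_n$ be the affine surface
\begin{equation}\label{eq:Sn}
\mathbb S_n:\quad \lambda au^2+G(a,z)=n.
\end{equation}
Let $\mathcal N_n(B)$ be the set of integer points $(a,z,u)$ of $\mathbb S_n$ which satisfy $\max(|a|,|z|,|u|)\le B$ and lie on no complex line contained in $\mathbb S_n$.

\begin{thm}\label{thm:flex}
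Uniformly for $n\in\Z$ and $B\ge 2$, we have
$$
|\mathcal N_n(B)|\ll_{\lambda,G}\frac{B}{\log B}.
$$
\end{thm}

\begin{rem}
A nonsingular ternary cubic form $F$ over $\Q$ with a rational flex can be put in Weierstrass form by a rational linear substitution. So Theorem \ref{thm:flex} applies to all the surfaces $F=n$. For example, uniformly in $n\ne 0$, the equation $x^3+y^3+z^3=n$ has $O(B/\log B)$ integer solutions with
$$
\max(|x|,|y|,|z|)\le B,\qquad (x+y)(y+z)(z+x)\ne 0 .
$$
When $n$ is a cube and $|n|\le B^3$, the solutions with $(x+y)(y+z)(z+x)=0$ number $\gg B$, and therefore dominate.
\end{rem}

We save a power of $B$ for the points whose coordinate $a$ has a divisor of moderate size.

\begin{thm}\label{thm:divisor}
There is a constant $C=C(\lambda,G)$ with the following property. Uniformly for $n\in \Z$, $B\ge 2$ and $1\le Q\le B^{1/50}$, the number of points of $\mathcal N_n(B)$ for which $a$ has a divisor in $[Q,B^{1/50}]$ is
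$$
\ll_{\lambda,G}\frac{B(\log B)^C}{Q}.
$$
\end{thm}

\begin{rem}
We do not lower the exponent $1/k$ in \eqref{eq:trivial} for $k=3$ or $4$. For cubes, Theorem \ref{thm:divisor} locates the obstacle. Put $B=2n^{1/3}$. In all but $O(n^{33/100+\varepsilon})$ of the representations of $n$, each of $x+y$, $y+z$ and $z+x$ is the product of an integer at most $B^{1/100}$ and of primes exceeding $B^{1/100}$. Our argument gives nothing beyond Theorem \ref{thm:cubes} when these three sums are prime.
\end{rem}

Here is the principle of the proof for cubes. Equation \eqref{eq:Sn} forces $z$ to be a root of a cubic congruence modulo $a$. There are roughly $B$ such pairs $(a,z)$, which is the trivial bound again. We remove a small factor from $a$, writing $a=sb$, and keep only $b$ and the root modulo $b$. Solutions which become indistinguishable in this way are images of one another under linear maps of the $(a,z)$-plane of small height. Six of them give a point on a cover of the plane of degree $64$, and such points are scarce. So it suffices to count the pairs consisting of $b$ and a root modulo $b$, and there are fewer of these.

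The treatment of multiple representations as points on an auxiliary surface, with the lines set apart, is the one used for binary forms by Heath-Brown \cite[Theorem 8]{HB1}, Stewart and Xiao \cite{SX}, and Fouvry and Waldschmidt \cite[Th\'eor\`eme 3.1]{FW}. Writing a sum of two cubes in terms of $x+y$ and a square is classical; see Hooley \cite{Ho}. Stewart \cite{St} classifies the solutions of a Thue equation by means of a large divisor of the right-hand side. The gain obtained from small factors is reminiscent of the argument of Ellenberg and Venkatesh \cite{EV} for torsion in class groups.

Throughout, $p$ denotes a prime and $\tau$ the divisor function.

\section{Simultaneous square values of polynomials}

This section contains the two geometric tools. We say that nonzero polynomials $g_1,\dots,g_m\in\Z[X_1,X_2]$ are {\it independent} if no product $\prod_{l\in I}g_l$, with $\emptyset\ne I\subset\{1,\dots,m\}$, is a square in $\C(X_1,X_2)$.

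\begin{prop}\label{prop:squares}
Let $m\ge 1$, $A\ge 1$, $\varepsilon>0$ and $H\ge 2$. Let $g_1,\dots,g_m$ be independent polynomials of degree at most $4$, with coefficients of absolute value at most $H^A$. Consider the points $\mathbf x\in\Z^2\cap[-H,H]^2$ at which all the $g_l(\mathbf x)$ are squares of integers. They lie on
$$
O\bigl(H^{2^{1-m/2}+\varepsilon}\bigr)
$$
plane algebraic curves of degree $O(1)$. The implied constants depend only on $m$, $A$ and $\varepsilon$.
\end{prop}

\begin{lem}\label{lem:curves}
Let $\mathbb X\subset\C^3$ be an irreducible surface of degree at most $d$. Let $f$ be a polynomial of degree at most $d$ which does not vanish identically on $\mathbb X$. Remove from $\mathbb X\cap\{f=0\}$ those of its lines which contain at least two integer points. For $B\ge 1$, what remains has $O_{d,\varepsilon}(B^{1/2+\varepsilon})$ integer points in $[-B,B]^3$.
\end{lem}

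Proposition \ref{prop:squares} is an instance of the $p$-adic determinant method \cite[Theorem 14]{HB1}, which Broberg \cite{Br} applied to covers of the plane. We prove it in full, because uniformity in the $g_l$ is essential for us.

\subsection{Proof of Proposition \ref{prop:squares}}

The points at which some $g_l$ vanishes lie on $m$ curves, and we discard them. Put $\kappa=2^{-m/2}+\varepsilon/2$. At any remaining point, $2g_1(\mathbf x)\cdots g_m(\mathbf x)$ is a nonzero integer of size $H^{O(1)}$. It therefore has fewer than $J=J(m,A)$ prime factors exceeding $H^\kappa$. The $J$ smallest primes exceeding $H^\kappa$ are $O(H^\kappa)$. So we may fix one of them, say $p$, and consider only the points with $p\nmid 2g_1(\mathbf x)\cdots g_m(\mathbf x)$.

Write $g_l(\mathbf x)=v_l^2$ with $v_l>0$. Sort the points according to the class of $(x_1,x_2,v_1,\dots,v_m)$ modulo $p$. There are at most $2^mp^2\ll H^{2\kappa}$ classes. It suffices to place the points of each class on one curve of bounded degree.

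Let $D$ be an integer to be chosen. Consider the $M=2^{m-1}(D+1)(D+2)$ monomials
\begin{equation}\label{eq:monomials}
x_1^ix_2^jv_1^{e_1}\cdots v_m^{e_m}\qquad (i+j\le D,\ e_l\in\{0,1\}).
\end{equation}
Let $\Delta\in\Z$ be the determinant of their values at $M$ points of one class. The mean of $i+j$ in \eqref{eq:monomials} is $2D/3$. Hence, for some $C_0=C_0(m,A)$,
\begin{equation}\label{eq:upper}
|\Delta|\le M^M H^{M(2D/3+C_0)}.
\end{equation}

Fix a point $(\mathbf x^0,v_1^0,\dots,v_m^0)$ of the class. At every point of the class we have, in $\Z_p$,
$$
v_l=v_l^0\sum_{h\ge 0}\binom{1/2}{h}\Bigl(\frac{g_l(\mathbf x)-g_l(\mathbf x^0)}{g_l(\mathbf x^0)}\Bigr)^h,
$$
since both sides are square roots of $g_l(\mathbf x)$ congruent to $v_l^0$ modulo $p$. So each monomial \eqref{eq:monomials} is given on the class by a power series, with coefficients in $\Z_p$, in $x_1-x_1^0$ and $x_2-x_2^0$. Both differences are divisible by $p$.

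By multilinearity, $\Delta$ is a convergent $\Z_p$-linear combination of determinants formed from $M$ distinct monomials in these two differences. When the monomials in two variables are listed by increasing degree, the $h$-th has degree at least $\sqrt{2h}-2$. Thus $p^\nu\mid\Delta$ for an integer $\nu$ with
\begin{equation}\label{eq:lower}
\nu\ge\sum_{h\le M}\bigl(\sqrt{2h}-2\bigr)\ge M\Bigl(\frac23\sqrt{2M}-2\Bigr)\ge M\Bigl(\frac23\,2^{m/2}D-2\Bigr).
\end{equation}
Choose $D\ge 3$ such that $2^{m/2}\varepsilon D/3\ge C_0+2\kappa+1$. Since $p>H^\kappa$, \eqref{eq:lower} gives
$$
p^\nu\ge H^{M(2D/3+C_0+1)}.
$$
We may suppose that $H>M$, as otherwise there are only $O(1)$ points in all. Then \eqref{eq:upper} shows that $\Delta=0$.

It follows that a nontrivial rational linear combination $\Phi$ of the monomials \eqref{eq:monomials} vanishes on the whole class. This is also true if the class has fewer than $M$ points. By independence, the $2^m$ products $\prod_l\sqrt{g_l}^{\,e_l}$ are linearly independent over $\Q(X_1,X_2)$. Therefore
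$$
\prod \Phi\bigl(X_1,X_2,\pm\sqrt{g_1},\dots,\pm\sqrt{g_m}\bigr),
$$
where the product is over all choices of signs, is a nonzero element of $\Q[X_1,X_2]$. It has degree $O(1)$ and vanishes at every point of the class. \qed

\subsection{Proof of Lemma \ref{lem:curves}}

By B\'ezout's theorem, the intersection is a union of $O_d(1)$ irreducible curves of degree $O_d(1)$. The lines which have not been removed contribute $O_d(1)$ integer points.

Let $\Gamma$ be a component which is not a line. Some coordinate, say $x$, is nonconstant on $\Gamma$. Some other coordinate, say $y$, is not an affine function of $x$ on $\Gamma$. The projection to the $(x,y)$-plane maps $\Gamma$ into an irreducible curve of degree $e$ with $2\le e\ll_d1$, and its fibres on $\Gamma$ have $O_d(1)$ points.

If this plane curve is not defined over $\Q$, it has at most $e^2$ rational points, again by B\'ezout's theorem. Otherwise we use the theorem of Bombieri and Pila \cite{BP}: an absolutely irreducible plane curve of degree $e$ has $O_{e,\varepsilon}(B^{1/e+\varepsilon})$ integer points in $[-B,B]^2$. \qed

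\begin{rem}\label{rem:k5}
The function $x^k+y^k+z^k$ is strictly convex on the positive octant. Hence a line contained in the surface \eqref{eq:main} carries at most one positive solution.

Put $B=n^{1/k}$. By Salberger's covering theorem, in the form \cite[Theorem 1.2]{BV} with $q=1$, all but $O(B^{2/\sqrt k+\varepsilon})$ of the solutions lie on $O(B^{1/\sqrt k+\varepsilon})$ proper sections of the surface, of bounded degree. For $k\ge 5$, Lemma \ref{lem:curves} then gives $r_k(n)\ll B^{1/2+1/\sqrt k+\varepsilon}$. This weak form of \eqref{eq:salberger} is enough for Corollary \ref{cor:all}.
\end{rem}

\section{Auxiliary counting results}

\subsection{Roots of binomial congruences}

Let $k\in\{3,4\}$, let $c\ne 0$ and $n$ be integers, and put
\begin{equation}\label{eq:rho}
\rho(q)=\bigl|\{t\bmod q \mid ct^k\equiv n\bmod q\}\bigr|.
\end{equation}
This is a multiplicative function. We need bounds for it which do not depend on $n$.

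\begin{lem}\label{lem:rho}
For every prime power $p^j$ we have
\begin{equation}\label{eq:rhop}
\rho(p^j)\le 2k|c|\,p^{\,j-\lceil j/k\rceil},
\end{equation}
and $\rho(p^j)\le 2k$ if $p\nmid cn$. For each $A\ge 0$ there is $C=C(c,A)$ such that, for $X\ge 2$ and every prime $p$,
\begin{equation}\label{eq:rhosum}
\sum_{q\le X}\frac{\tau(q)^A\rho(q)}{q}\ll(\log X)^C,
\qquad
\sum_{\substack{q\le X\\ p\mid q}}\frac{\rho(q)}{q}\ll\frac{(\log X)^C}{p}.
\end{equation}
The implied constants depend only on $c$ and $A$.
\end{lem}

\begin{proof}
Suppose first that $c=1$. If $p^j\mid n$, there are exactly $p^{j-\lceil j/k\rceil}$ roots. Otherwise there are none unless $p^{kh}\,\Vert\, n$ for some $h$ with $kh<j$. In that case $t=p^ht_1$, where $t_1^k$ is a given unit modulo $p^{j-kh}$. There are at most $2k$ such classes $t_1$ modulo $p^{j-kh}$, so $\rho(p^j)\le 2kp^{(k-1)h}$. Finally,
$$
(k-1)h\le\lfloor (k-1)j/k\rfloor=j-\lceil j/k\rceil,
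$$
and $h=0$ if $p\nmid n$.

For general $c$, the congruence implies $(ct)^k\equiv c^{k-1}n$. Multiplication by $c$ modulo $p^j$ is at most $|c|$-to-one, and is bijective if $p\nmid c$. This proves the first two assertions.

From \eqref{eq:rhop} we get $\sum_{j\ge1}(j+1)^A\rho(p^j)p^{-j}\ll 1/p$. We obtain \eqref{eq:rhosum} on bounding each sum by an Euler product.
\end{proof}

\subsection{A sieve bound}

The next lemma is a standard consequence of Selberg's sieve.

\begin{lem}\label{lem:sieve}
Let $X\ge 2$. For each prime $p\le X$, let $\Omega_p$ be a set of fewer than $2p$ residue classes modulo $p^2$. The number of integers in $[1,X]$ which lie in none of these classes is
$$
\ll X\exp\Bigl(-\sum_{p\le X}\frac{|\Omega_p|}{p^2}\Bigr),
$$
with an absolute implied constant.
\end{lem}

\begin{proof}
Put $g(p)=|\Omega_p|/p^2<2/p$, and extend $g$ multiplicatively to squarefree integers. For squarefree $d$, the number of integers in $[1,X]$ which lie in $\Omega_p$ for every $p\mid d$ is $g(d)X+O(d^2)$. With $R=X^{1/7}$, Selberg's sieve \cite[Chapter 3]{HR} gives the upper bound $X/V+O(R^6)$, where
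$$
V=\sum_{d\le R}\mu^2(d)\prod_{p\mid d}\frac{g(p)}{1-g(p)}\ge\sum_{d\le R}\mu^2(d)g(d).
$$
Now
$$
V\prod_{p\le R}\Bigl(1+\frac2p-g(p)\Bigr)\ge\sum_{d\le R}\mu^2(d)\frac{\tau(d)}{d}\gg(\log X)^2 .
$$
By Mertens' theorem, $V\gg\exp\bigl(\sum_{p\le X}g(p)\bigr)$. The term $R^6=X^{6/7}$ is acceptable, because this exponential is $O((\log X)^2)$.
\end{proof}

\section{Points of a cubic surface with a common divisor}

In this section and the next, implied constants may depend on $\lambda$ and $G$, and $B$ is large. We put
$$
L=B^{1/50},
$$
and we define $\rho$ by \eqref{eq:rho} with $k=3$ and $c=G(0,1)$.

The surface $\mathbb S_0$ is a cone, so $\mathcal N_0(B)$ is empty. We may therefore assume that
\begin{equation}\label{eq:nsize}
0<|n|\ll B^3 .
\end{equation}
A point of $\mathbb S_n$ with $a=0$ lies on a line of $\mathbb S_n$ parallel to the $u$-axis. Hence $a\ne0$ on $\mathcal N_n(B)$.

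\begin{prop}\label{prop:key}
Let $\mathcal R$ be any set of integers in $[1,B]$. The number of points of $\mathcal N_n(B)$ for which $a=sb$, with $b\in\mathcal R$, $s\in\Z$ and $|s|\le L$, is
$$
\ll\sum_{b\in\mathcal R}\rho(b)+\frac{B(\log B)^C}{L},
$$
where $C$ depends only on $G$.
\end{prop}

\subsection{A family of cubic polynomials}

For integers $s\ne 0$ and $j$, put
$$
h_{s,j}(X_1,X_2)=n-G(sX_1,\,X_2+jX_1).
$$

\begin{lem}\label{lem:h}
The polynomials $h_{s,j}$ are irreducible over $\C$. Two of them are proportional only if they are equal. Each of them arises from at most six pairs $(s,j)$.
\end{lem}

\begin{proof}
Write $G(a,z)=c\prod_{i=1}^3(z-\theta_ia)$, where the $\theta_i$ are distinct. Then
$$
h_{s,j}=n-c\prod_{i=1}^3\bigl(X_2-(s\theta_i-j)X_1\bigr).
$$
The cubic form on the right has distinct linear factors, and $n\ne0$. So the projective curve defined by $h_{s,j}$ is nonsingular, and hence irreducible. The second assertion holds because all the $h_{s,j}$ have constant term $n$. Finally, $h_{s,j}$ determines the set $\{s\theta_i-j\mid 1\le i\le 3\}$, and the pair $(s\theta_1-j,\,s\theta_2-j)$ determines $(s,j)$.
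\end{proof}

The equation of $\mathbb S_n$ is $\lambda au^2=h_{1,0}(a,z)$. By the lemma, $a$ and $h_{1,0}$ are coprime and $h_{1,0}/a$ is not a square in $\C(a,z)$. Hence $\mathbb S_n$ is irreducible.

\subsection{Proof of Proposition \ref{prop:key}}

For each point under consideration, choose one factorization $a=sb$ as in the statement. Attach to the point the {\it label}
$$
\Bigl(b,\ z\bmod b,\ \Bigl\lfloor\frac{z}{bL}\Bigr\rfloor\Bigr).
$$
Reducing \eqref{eq:Sn} modulo $b$ gives $cz^3\equiv n\bmod b$. By \eqref{eq:rhosum}, the number of labels is at most
\begin{equation}\label{eq:labels}
\sum_{b\in\mathcal R}\rho(b)\Bigl(\frac{2B}{bL}+2\Bigr)\ll\sum_{b\in\mathcal R}\rho(b)+\frac{B(\log B)^C}{L}.
\end{equation}
Call a label {\it crowded} if it is attached to more than $60$ points. The number of points whose label is not crowded is at most $60$ times \eqref{eq:labels}. It remains to show that only $O(B/L)$ points have a crowded label.

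Let $P=(s_1b,z,u_1)$ be such a point. Every point with the same label has the form
$$
(sb,\ z+jb,\ u),\qquad 0<|s|\le L,\quad |j|<L,
$$
and we associate with it the polynomial $h_{s,j}$. A pair $(s,j)$ comes from at most two points, since it determines $u^2$. By Lemma \ref{lem:h}, a polynomial comes from at most $12$ points. So we can find six points
$$
(s_lb,\ z+j_lb,\ u_l)\qquad(1\le l\le 6)
$$
with this label whose polynomials $h_{s_l,j_l}$ are distinct. We may take $P$ as the first of them, so that $j_1=0$. Put
$$
g_l(X_1,X_2)=\lambda s_lX_1\,h_{s_l,j_l}(X_1,X_2).
$$
Equation \eqref{eq:Sn} gives
\begin{equation}\label{eq:sixsquares}
g_l(b,z)=(\lambda s_lbu_l)^2\qquad(1\le l\le 6).
\end{equation}
By Lemma \ref{lem:h}, the irreducible polynomial $h_{s_l,j_l}$ divides $g_l$ exactly once and divides no other $g_{l'}$. So $g_1,\dots,g_6$ are independent. They have degree $4$, and by \eqref{eq:nsize} their coefficients are at most $B^4$ in absolute value.

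For given $n$, these polynomials depend only on the tuple $(s_1,\dots,s_6,j_2,\dots,j_6)$, and not on $b$ or $z$. There are $O(L^{11})$ such tuples. Fix one of them. By \eqref{eq:sixsquares} and Proposition \ref{prop:squares}, with $m=6$ and $H=B$, the pair $(b,z)$ is a zero of one of $O(B^{1/4+\varepsilon})$ nonzero polynomials $f$ of bounded degree. Thus $P$ satisfies
$$
f(a/s_1,z)=0 .
$$
This equation does not hold identically on $\mathbb S_n$, because every $(a,z)\in\C^2$ with $a\ne0$ lifts to $\mathbb S_n$. Moreover $P$ lies on no line of $\mathbb S_n$. So Lemma \ref{lem:curves} leaves $O(B^{1/2+\varepsilon})$ possibilities for $P$, for each $f$.

In all, the number of points with a crowded label is
$$
\ll L^{11}B^{3/4+2\varepsilon}=B^{97/100+2\varepsilon}.
$$
For $\varepsilon=1/200$ this equals $B/L$. \qed

\section{Proof of Theorems \ref{thm:cubes}, \ref{thm:flex} and \ref{thm:divisor}}

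\subsection{Proof of Theorem \ref{thm:divisor}}

Apply Proposition \ref{prop:key}, taking for $\mathcal R$ the set of all integers in $[1,B/Q]$. By \eqref{eq:rhosum},
$$
\sum_{b\le B/Q}\rho(b)\le\frac BQ\sum_{b\le B}\frac{\rho(b)}{b}\ll\frac{B(\log B)^C}{Q}.
$$
Since $Q\le L$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm:flex}}

Put $w=B^{1/100}$, so that $w^2=L$. For a point of $\mathcal N_n(B)$, write $a=sb$, where $b\ge1$ has no prime factor $\le w$ and $s$ has no prime factor $>w$.

\smallskip
\noindent $\bullet$ Suppose that $|s|>w$. Multiplying together the prime factors of $s$ one at a time, we find a divisor of $a$ in $(w,w^2]$. By Theorem \ref{thm:divisor}, there are $O(B(\log B)^C/w)$ such points.

\smallskip
\noindent $\bullet$ Suppose that $|s|\le w$. We apply Proposition \ref{prop:key} to the set $\mathcal R$ of integers in $[1,B]$ with no prime factor $\le w$. In Lemma \ref{lem:sieve}, let $\Omega_p$ consist of the multiples of $p$ when $p\le w$, and be empty otherwise. This gives $|\mathcal R|\ll B/\log B$.

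An element $b$ of $\mathcal R$ has at most $100$ prime factors. If $b$ is coprime to $cn$, then $\rho(b)\le 6^{100}$ by Lemma \ref{lem:rho}. By \eqref{eq:nsize}, only $O(1)$ primes $p>w$ divide $cn$. For each of them, \eqref{eq:rhosum} gives
$$
\sum_{\substack{b\le B\\ p\mid b}}\rho(b)\le B\sum_{\substack{b\le B\\ p\mid b}}\frac{\rho(b)}{b}\ll\frac{B(\log B)^C}{w}.
$$
Hence $\sum_{b\in\mathcal R}\rho(b)\ll B/\log B$.

\smallskip
Each case therefore contributes $O(B/\log B)$ points. \qed

\subsection{Proof of Theorem \ref{thm:cubes}}

The substitution $a=x+y$, $u=x-y$ turns $x^3+y^3+z^3=n$ into
$$
3au^2+a^3+4z^3=4n.
$$
This is the surface $\mathbb S_{4n}$ for $\lambda=3$ and $G(a,z)=a^3+4z^3$. Its projective closure is nonsingular, so it contains $27$ lines. Each of them carries at most one positive solution, by Remark \ref{rem:k5}. Thus
$$
r_3(n)\le\bigl|\mathcal N_{4n}(2n^{1/3})\bigr|+27,
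$$
and Theorem \ref{thm:flex} applies. \qed

\section{Proof of Theorem \ref{thm:fourth}}

Let $\varepsilon>0$ be fixed, and let $n$ be large in terms of $\varepsilon$. Put $B=n^{1/4}$ and $L=B^{1/50}$. Let $\mathbb T$ be the irreducible surface $x^4+y^4+z^4=n$. A {\it solution} means a point of $\mathbb T$ with positive integer coordinates. Since $\mathbb T(\R)$ is bounded, no line of $\mathbb T$ contains two integer points.

\subsection{Two norm equations}

We use the identity
$$
x^4+y^4+(x+y)^4=2(x^2+xy+y^2)^2 .
$$
For $d\in\{1,2\}$, we attach to each solution an integer $t$ and an element $W$ of $\Z[\sqrt{-d}]$, and we define a polynomial $M_d$, as follows:
$$
\begin{array}{llll}
d=1:\ & t=z, & W=x^2+\sqrt{-1}\,y^2, & M_1(t)=n-t^4,\\[3pt]
d=2:\ & t=x+y,\ & W=z^2+\sqrt{-2}\,(x^2+xy+y^2),\ & M_2(t)=n+t^4.
\end{array}
$$
Both rings have unique factorization, and each has at most $4\tau(q)$ elements of norm $q\ge1$. In both cases the following properties hold.

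\begin{enumerate}
\item[(i)] We have $|W|^2=M_d(t)$, with $1\le t\le 2B$ and $0<M_d(t)\le 17B^4$.
\item[(ii)] The real part of $W$ is the square of a positive integer.
\item[(iii)] A pair $(t,W)$ comes from at most two solutions.
\item[(iv)] Write $W=W_1+\sqrt{-d}\,W_2$. The polynomial map $(W_1,W_2)$ sends $\mathbb T(\C)$ onto $\C^2$.
\end{enumerate}

These are clear for $d=1$. For $d=2$, property (iii) follows from $xy=t^2-W_2$. For (iv), choose complex numbers $z$ and $t$ with $z^2=W_1$ and $t^4=W_1^2+2W_2^2-n$, and then solve $x+y=t$, $xy=t^2-W_2$.

Let $\mathcal T_d$ be the set of integers $t\in[1,2B]$ for which $M_d(t)$ is the norm of a nonzero element of $\Z[\sqrt{-d}]$. Theorem \ref{thm:fourth}, with $2\varepsilon$ in place of $\varepsilon$, is a consequence of the next two propositions.

\begin{prop}\label{prop:T}
We have
$$
\min\bigl(|\mathcal T_1|,|\mathcal T_2|\bigr)\ll\frac{B\log\log B}{(\log B)^{1/4}}.
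$$
\end{prop}

\begin{prop}\label{prop:mult}
For each $d\in\{1,2\}$ we have
$$
r_4(n)\ll_\varepsilon(\log B)^\varepsilon\,|\mathcal T_d|+\frac{B}{\log B}.
$$
\end{prop}

We use two equations so that nothing needs to be known about the distribution of the Legendre symbols $(\frac np)$.

\subsection{Proof of Proposition \ref{prop:T}}

Let $p\equiv 7\bmod 8$, with $p\nmid n$. Neither $-1$ nor $-2$ is a square modulo $p$, so $p$ is inert in both rings. Hence $p$ never divides $M_d(t)$ exactly once when $t\in\mathcal T_d$.

Exactly one of $n$ and $-n$ is a square modulo $p$. Since $p\equiv3\bmod4$, each nonzero square has exactly two fourth roots modulo $p$. So for exactly one $d$, the polynomial $M_d$ has two simple roots modulo $p$. For this $d$, there are $2(p-1)$ classes $t$ modulo $p^2$ with $p\,\Vert\,M_d(t)$, and $\mathcal T_d$ avoids them.

Apply Lemma \ref{lem:sieve} to $\mathcal T_1$ and to $\mathcal T_2$, and multiply the two bounds. We get
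$$
|\mathcal T_1|\,|\mathcal T_2|\ll B^2\exp\Bigl(-\sum_{\substack{p\le 2B,\ p\nmid n\\ p\equiv7\bmod8}}\frac2p\Bigr)\ll\frac{B^2(\log\log B)^2}{(\log B)^{1/2}}.
$$
Here we have used Mertens' theorem for the progression $7\bmod 8$, and the bound $\sum_{p\mid n}1/p\le\log\log\log n+O(1)$. \qed

\subsection{Values of $M_d$ with a large smooth part}

Fix $d$, and put
$$
U=\frac{\varepsilon}{250}\log\log B,\qquad w=L^{1/U}.
$$
As $n$ is large, $U\ge1$ and $w$ is large. For $t\in\mathcal T_d$, let $\sigma(t)$ be the largest divisor of $M_d(t)$ with no prime factor $>w$. The next lemma follows a familiar pattern, which goes back to Erd\H os \cite{Er}.

\begin{lem}\label{lem:smooth}
We have
$$
\sum_{\substack{t\in\mathcal T_d\\ \sigma(t)>L}}\tau(M_d(t))\ll_\varepsilon\frac{B}{\log B}.
$$
\end{lem}

\begin{proof}
Let $\rho(q)$ be the number of roots of $M_d$ modulo $q$. Lemma \ref{lem:rho} applies with $k=4$ and $c=1$. For $q\le B$, the number of $t\le 2B$ with $q\mid M_d(t)$ is $O(B\rho(q)/q)$.

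We first bound the second moment, by a device of Landreau \cite{La}. An integer $N\le B^5$ has at most $10$ prime factors exceeding $B^{1/2}$, counted with multiplicity. Its other prime factors can be grouped into products not exceeding $B$, all but at most one of which exceed $B^{1/2}$. There are at most $11$ such products. Since $\tau$ is submultiplicative,
$$
\tau(N)^2\le 2^{20}\sum_{q\mid N,\ q\le B}\tau(q)^{22}.
$$
By \eqref{eq:rhosum}, there is an absolute constant $C_1$ such that
\begin{equation}\label{eq:second}
\sum_{t\in\mathcal T_d}\tau(M_d(t))^2\ll B(\log B)^{C_1}.
\end{equation}

Next, if $\sigma(t)>L$, then $\sigma(t)$ has a divisor $q$ with $L<q\le Lw\le B$. Let $K\ge1$ be fixed and put $\alpha=K/\log w$. We may assume that $\alpha\le 1/8$. By Rankin's trick, the number of $t\in\mathcal T_d$ with $\sigma(t)>L$ is
\begin{equation}\label{eq:rankin}
\ll BL^{-\alpha}\prod_{p\le w}\Bigl(1+\sum_{j\ge1}\frac{\rho(p^j)}{p^{j(1-\alpha)}}\Bigr).
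\end{equation}
Using \eqref{eq:rhop}, and grouping the $j$ according to $l=\lceil j/4\rceil$, we see that the inner sum is at most
$$
32\sum_{l\ge1}p^{-l(1-4\alpha)}\le C_2\,\frac{p^{4\alpha}}{p}\le\frac{C_2}{p}\Bigl(1+e^{4K}\,\frac{\log p}{\log w}\Bigr),
$$
where $C_2$ is absolute. The product in \eqref{eq:rankin} is therefore $O_K((\log B)^{C_2})$. On the other hand,
$$
L^{-\alpha}=e^{-KU}=(\log B)^{-K\varepsilon/250}.
$$
Choose $K$ with $K\varepsilon/250\ge C_1+C_2+2$. Then \eqref{eq:rankin} is $O_\varepsilon(B(\log B)^{-C_1-2})$. The lemma now follows from \eqref{eq:second} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mult}}

By (i) and (iii), a given $t$ comes from at most $8\tau(M_d(t))$ solutions. So Lemma \ref{lem:smooth} disposes of the solutions with $\sigma(t)>L$.

For each of the other solutions, choose a factorization in $\Z[\sqrt{-d}]$ of the form
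$$
W=\gamma\delta,\qquad|\delta|^2=\sigma(t)\le L,
$$
by collecting in $\delta$ the prime factors which lie above primes $p\le w$. Attach to the solution the label $(t,\gamma)$.

The integer $|\gamma|^2=M_d(t)/\sigma(t)$ is determined by $t$. It is at most $B^5$, and all its prime factors exceed $w=B^{1/(50U)}$. It therefore has at most $250U$ prime factors, counted with multiplicity. Hence the number of labels is at most
$$
4\cdot2^{250U}|\mathcal T_d|\le4(\log B)^\varepsilon|\mathcal T_d|.
$$
Call a label crowded if it is attached to more than $14$ solutions. It suffices to show that $O(B/\log B)$ solutions have a crowded label.

Let $P$ be such a solution, with label $(t,\gamma)$. By (iii), there are eight solutions with this label, the first being $P$, whose factors $\delta_1,\dots,\delta_8$ are distinct. These factors have the same absolute value. No two of them are opposite, because each $\gamma\delta_l$ has positive real part. So they are pairwise linearly independent over $\R$. It follows that the linear forms
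$$
g_l(X_1,X_2)=\operatorname{Re}\bigl((X_1+\sqrt{-d}\,X_2)\,\delta_l\bigr)\in\Z[X_1,X_2]\qquad(1\le l\le8)
$$
are pairwise nonproportional, and hence independent. Their coefficients are at most $2L^{1/2}$ in absolute value. Write $\gamma=\gamma_1+\sqrt{-d}\,\gamma_2$. Then $|\gamma_1|,|\gamma_2|\le5B^2$, and by (ii) all the $g_l(\gamma_1,\gamma_2)$ are squares.

There are $O(L^8)$ possible tuples $(\delta_1,\dots,\delta_8)$. Fix one of them. We apply Proposition \ref{prop:squares} with $m=8$ and $H=5B^2$. It shows that $(\gamma_1,\gamma_2)$ is a zero of one of $O(B^{1/4+1/100})$ nonzero polynomials of bounded degree.

At $P$ we have $\gamma=W/\delta_1$, and division by $\delta_1$ is an invertible linear change of coordinates. So each of these polynomials gives a nonzero polynomial in $(W_1,W_2)$. By (iv), it does not vanish identically on $\mathbb T$. By Lemma \ref{lem:curves}, it vanishes at $O(B^{1/2+1/100})$ solutions.

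The number of solutions with a crowded label is therefore
$$
\ll L^8B^{3/4+1/50}=B^{93/100}.
$$
This proves Proposition \ref{prop:mult}, and with it Theorem \ref{thm:fourth}. \qed

\end{document}
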